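\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ctn}[thm]{Construction}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{qst}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Pair}{\operatorname{Pair}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\T}{\operatorname{T}}
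\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}

\title[A simple AH algebra with no finite symmetries]{A simple AH algebra with no finite group actions and no subalgebras of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L55; Secondary 46L35, 46L37, 55P91.}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite-dimensional simple separable unital AH algebra $A$ which has no proper unital C*-subalgebra of finite index. It follows that:
\begin{enumerate}
\item $\Aut(A)$ is torsion free, so no finite group and no compact Lie group acts nontrivially on $A$.
\item $A$ is not a crossed product by a nontrivial finite group, by $\Z$, or by any other discrete group with a proper subgroup of finite index.
\end{enumerate}
The main topological input is the generalized Sullivan conjecture.
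\end{abstract}

\tableofcontents

\section{Introduction}

Amenable operator algebras usually have many finite symmetries. Every finite group acts outerly on the hyperfinite $\mathrm{II}_1$ factor, and this factor has subfactors of every index allowed by Jones's theorem \cite{Jo}. Classifiable C*-algebras behave similarly. If $A$ absorbs the Jiang--Su algebra $\cZ$ \cite{JS}, then $A\cong A\otimes\cZ^{\otimes G}$, and a finite group $G$ acts by permuting the tensor factors. Among separably acting $\mathrm{II}_1$ factors, symmetry can only be removed by giving up amenability. The factors without outer automorphisms in \cite{IPP}, and those without nontrivial subfactors of finite index in \cite{Va}, are built using property~(T).

Finite group actions on simple C*-algebras which do not absorb $\cZ$ have been studied through the Cuntz semigroup and the radius of comparison \cite{AGP,AV,AVP}. For every finite group, Asadi-Vasfi \cite{AV} constructs pointwise outer actions on simple AH algebras with positive radius of comparison. He also finds an obstruction: if $0<\rc(A)<\infty$, no action of a nontrivial finite group on $A$ is both Rokhlin and strictly approximately inner. In constructions of this kind the algebra and the action are made together. This leaves a basic question open. Must a simple nuclear C*-algebra, given in advance, carry a nontrivial finite group action at all? Automorphisms are never in short supply, since a separable C*-algebra without continuous trace has uncountably many outer ones \cite{Ph}.

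We answer the question in the negative. In fact, we exclude the more general finite symmetries which are encoded by inclusions of finite index in the sense of Watatani.

\begin{thm}\label{T_Main}
There is an infinite-dimensional simple separable unital AH algebra $A$ such that the only unital C*-subalgebra of finite index in $A$ is $A$ itself.
\end{thm}

\begin{cor}\label{C_Main}
The algebra $A$ of Theorem~\ref{T_Main} has the following properties.
\begin{enumerate}
\item $\Aut(A)$ is torsion free. Every action of a finite group or a compact Lie group on $A$ is trivial.
\item $A$ is not isomorphic to a reduced crossed product $C^*_{\mathrm r}(G,D,\alpha)$ in which $D$ is unital and $G$ is a discrete group with a proper subgroup of finite index.
\item $A$ is not the Cuntz--Pimsner algebra of a nonzero correspondence.
\item $A$ has no nontrivial projections, $A$ is not $\cZ$-stable, and $\rc(A)>0$.
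\end{enumerate}
\end{cor}

We are not aware of an earlier example of an infinite-dimensional simple separable C*-algebra with torsion free automorphism group.

Our construction uses several known ideas. Twisting point evaluations by vector bundles is due to Villadsen \cite{Vi}, and letting one evaluation dominate in trace is due to Goodearl \cite{Go}. Infinite tensor products of twisted matrix bundles appear in \cite{HRW}. Elliott, Li, and Niu \cite{ELN} use the topology of the base space to show that a simple AH algebra need not be singly generated, and Toms \cite{To} develops related ``matrix-trapping'' arguments. Making a space rigid by attaching a dense family of distinguishable pieces goes back to de Groot \cite{dG}. The new ingredient is to twist by irreducible representations of finite $2$-groups and to apply the Sullivan conjecture. Roughly, this forces a conditional expectation on $A$ to preserve the fibers of a finite stage of the direct system. We arrange that these fibers have no continuous field of proper subalgebras of small index, even $2$-adically.

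Section~\ref{S_Prelim} collects what we need about the index and about $2$-adic completion. In Section~\ref{S_Spaces} we introduce spaces of subalgebras and of approximate expectations. The algebra is constructed in Section~\ref{S_Ctn}. In Section~\ref{S_Traces} we show that an expectation of finite index acts fiberwise over a distinguished set of extreme traces. The main theorem is proved in Section~\ref{S_Proof}, and Section~\ref{S_Open} lists some questions which our method does not settle.

\section{Preliminaries}\label{S_Prelim}

\begin{ntn}
Subalgebras of unital C*-algebras are C*-subalgebras containing the unit. We write $\tr$ for the normalized trace on a matrix algebra and $\|\cdot\|_2$ for the associated norm. The tracial state space of $A$ is $\T(A)$. Vector bundles are complex and Hermitian. If $F$ is a vector bundle over $X$, then $F(x)$ is its fiber at $x$, and $\Gamma(X,\End(F))$ is the C*-algebra of continuous sections of $\End(F)$.
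\end{ntn}

The following definition is from \cite{Wa}.

\begin{dfn}
A subalgebra $B$ of a unital C*-algebra $A$ has \emph{finite index} if there are a conditional expectation $E\colon A\to B$ and $u_1,\ldots,u_q\in A$ such that
\[
a=\sum_{i=1}^q u_iE(u_i^*a)
\]
for all $a\in A$. We call $(u_i)_{i=1}^q$ a \emph{quasi-basis}.
\end{dfn}

The next two lemmas are standard.

\begin{lem}\label{L_Index}
Let $E\colon A\to B$ have a quasi-basis $(u_i)_{i=1}^q$. Set $\lambda=\|\sum_i u_iu_i^*\|^{-1}$.
\begin{enumerate}
\item $E(a)\geq\lambda a$ for all $a\in A_+$.
\item For $\tau\in\T(A)$, the formula $\tau^E(a)=\sum_i\tau(E(u_i^*au_i))$ defines a positive trace on $A$ with $\|\tau^E\|\leq q$ and $\tau\circ E\leq\tau^E$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\in A$, writing $a=\sum_iu_iE(u_i^*a)$ as a row times a column gives
\[
a^*a\leq\lambda^{-1}\sum_iE(a^*u_i)E(u_i^*a)=\lambda^{-1}E(a^*a).
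\]
For (2), the map $\rho(a)=(E(u_i^*au_k))_{i,k}$ is a homomorphism from $A$ to $M_q(B)$, and $\tau^E=(\tau\otimes\Tr)\circ\rho$. The column $\xi=(E(u_i^*))_i$ satisfies $\xi^*\xi=1$ and $\xi^*\rho(a)\xi=E(a)$. So $\tau\circ E\leq\tau^E$.
\end{proof}

\begin{lem}\label{L_Fixed}
Let $\alpha$ be an action of a finite group $G$ on a simple unital C*-algebra $A$. Then $A^\alpha$ has finite index in $A$.
\end{lem}

\begin{proof}
Let $E$ be the average of the maps $\alpha_g$, and let $e\in C^*(G,A,\alpha)$ be the average of the canonical unitaries. Then $eae=E(a)e$ for $a\in A$. The crossed product is a finite direct sum of simple C*-algebras \cite[Theorem 3.1]{Ri}. So the closed ideal generated by $e$ has a unit $z$, which must belong to the dense ideal $\operatorname{span}(AeA)$. Write $z=\sum_ix_iey_i$. Expanding $z=zz^*$ and taking the square root of the positive matrix $(E(y_iy_k^*))_{i,k}$, we get $z=\sum_iu_ieu_i^*$ for suitable $u_i\in A$. Now $ae=zae=\sum_iu_iE(u_i^*a)e$, so $(u_i)$ is a quasi-basis.
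\end{proof}

We write $K^\wedge$ for the Bousfield--Kan $\mathbb F_2$-completion of a space $K$. We use the following facts from \cite[Chapter I]{BK}. The natural map $K\to K^\wedge$ is bijective on path components. The space $K^\wedge$ is the homotopy limit of a natural tower $(K_s)_{s\geq0}$. If $K$ is a finite complex, then each $K_s$ has finitely many components and finite homotopy groups.

The following theorem is the generalized Sullivan conjecture at the prime $2$. It was proved by Carlsson \cite{Ca}, by Dwyer, Miller, and Neisendorfer \cite{DMN}, and by Lannes \cite{La}, following Miller's solution \cite{Mi} for trivial actions.

\begin{thm}\label{T_Sullivan}
Let $\pi$ be a finite $2$-group and let $K$ be a finite $\pi$-CW complex. Then the natural map $(K^\pi)^\wedge\to(K^\wedge)^{h\pi}$ to the homotopy fixed point space is a weak equivalence.
\end{thm}

Below, a \emph{bundle} is a fiber bundle over a CW complex whose structure group is a compact Lie group, and whose fiber is a compact invariant semialgebraic subset of a finite-dimensional representation. With a linear action of a finite group, such a set is a finite equivariant CW complex \cite{PS}.

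\begin{dfn}
A \emph{$2$-adic section} of a bundle $\cK\to Z$ is a section of its fiberwise completion \cite[I.8]{BK}. Thus the space of $2$-adic sections is $\operatorname{holim}_{z\in Z}\cK_z^\wedge$.
\end{dfn}

Every section gives a $2$-adic section. One can restrict $2$-adic sections to subspaces of $Z$ and push them forward along maps of bundles. If $Z$ is connected, a $2$-adic section determines a path component of the total space of $\cK$, and is a $2$-adic section of that component.

\begin{lem}\label{L_Sections}
Let $\cK\to Z$ be a bundle.
\begin{enumerate}
\item Suppose that $Z$ is the union of finite complexes $Z_1\subset Z_2\subset\cdots$, the inclusions being cofibrations. If $\cK$ has no $2$-adic section over $Z$, then it has none over $Z_N$ for all sufficiently large $N$.
\item Let a finite $2$-group $\pi$ act linearly on the fiber, commuting with the structure group. Let $\cK_{h\pi}\to Z\times B\pi$ be the Borel construction. Then the natural map from $2$-adic sections of $\cK^\pi$ to $2$-adic sections of $\cK_{h\pi}$ is a weak equivalence. It is compatible with restriction to subspaces of $Z$ and to subgroups of $\pi$.
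\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $S_N$ be the space of sections over $Z_N$ of the fibration with fibers $(\cK_z)_N$. The space of $2$-adic sections over $Z$ is $\operatorname{holim}_NS_N$. Each $\pi_0(S_N)$ is finite by obstruction theory. If there are $2$-adic sections over infinitely many $Z_N$, then every $S_N$ is nonempty. So $\varprojlim\pi_0(S_N)$ is nonempty, and hence so is $\operatorname{holim}_NS_N$.

For (2), the space of $2$-adic sections of $\cK_{h\pi}$ is $\operatorname{holim}_{z\in Z}(\cK_z^\wedge)^{h\pi}$. Apply Theorem~\ref{T_Sullivan} to each fiber.
\end{proof}

\section{Subalgebras and approximate expectations}\label{S_Spaces}

In this section $F$ and $V$ are finite-dimensional Hilbert spaces. Applying the definitions fiberwise to vector bundles gives bundles, for which we use the same notation.

\begin{dfn}
Let $r=\dim(F)$ and let $d\in\Z_{>0}$.
\begin{enumerate}
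\item $\Sub_d(F)$ is the space of subalgebras $S\subset\End(F)$ with $1<\dim(S)\leq d$.
\item $\Pair(F)$ is the space of subalgebras $S\subset\End(F)\oplus M_r$ such that $\dim(S)>1$ and both coordinate projections are injective on $S$.
\end{enumerate}
The group $\U(F)$ acts on both spaces by conjugation in $\End(F)$.
\end{dfn}

We topologize these spaces by identifying a subalgebra with the orthogonal projection onto it. They are finite unions of orbits of $\U(F)$ and of $\U(F)\times\U(r)$ respectively. So they are compact semialgebraic manifolds. Note that $\Pair(\C)$ is empty.

\begin{dfn}\label{D_Theta}
For $j\in\Z_{>0}$ and $\delta\geq0$, let $\Theta_j^\delta(F,V)$ be the set of unital completely positive maps $\theta\colon\End(F)\to\End(F\otimes V)$ such that:
\begin{enumerate}
\item $\theta(t)\geq j^{-1}\,t\otimes1-\delta1$ whenever $0\leq t\leq1$.
\item $\|\theta(s)-\theta(t)\|_2\leq j\|s\otimes1-\theta(t)\|_2+\delta$ for all contractions $s$ and $t$.
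\item $\|\theta(t)-t\otimes1\|_2\geq j^{-1}$ for some contraction $t$.
\end{enumerate}
\end{dfn}

This set is compact, and it is semialgebraic by the Tarski--Seidenberg theorem. The group $\U(F)\times\U(V)$ acts on it by $\theta\mapsto\Ad(u\otimes v)\circ\theta\circ\Ad(u^*)$. Suppose that a group $\pi$ acts irreducibly on a Hilbert space $V'$. The $\pi$-fixed maps into $\End(F\otimes V\otimes V')$ are those of the form $\theta(\cdot)\otimes1$, and tensoring with $1$ does not affect the three conditions. Therefore
\begin{equation}\label{Eq_Fix}
\Theta_j^\delta(F,V\otimes V')^\pi=\Theta_j^\delta(F,V).
\end{equation}

\begin{lem}\label{L_Delta}
For every $F$ and $j$ there are $\delta\in(0,1/j]$ and a continuous $\U(F)$-equivariant map $\Theta_j^\delta(F,\C)\to\Sub_{j^3}(F)$.
\end{lem}

\begin{proof}
Let $\theta\in\Theta_j^0(F,\C)$. Taking $s=\theta(t)$ in Definition~\ref{D_Theta}(2) shows that $\theta$ is idempotent, and (1) shows that it is faithful. If $\theta(t)=t$, then $\theta(t^*t)-t^*t$ is positive and is killed by $\theta$, so it is zero. Thus $\theta$ is a conditional expectation onto a subalgebra $S$. By (3), $S$ is proper.

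Let $z_1,\ldots,z_c$ be the minimal central projections of $S$, and write $z_kS'\cong M_{m_k}$. If $e$ is a minimal projection in $z_kS'$, then $\theta(e)=\mu z_k$ for some $\mu\geq1/j$. Hence $m_k\leq j$. Next, let $e$ be the projection onto a unit vector $\xi$ with $\|z_k\xi\|^2=1/c$ for all $k$. Then $\theta(e)=\theta(\sum_kz_kez_k)$ has norm at most $1/c$. Hence $c\leq j$. It follows that $S'\in\Sub_{j^3}(F)$.

The map $\theta\mapsto S'$ is equivariant. It is continuous, since the range of an idempotent varies continuously and the subalgebras of $\End(F)$ form finitely many compact orbits. Regard $\Sub_{j^3}(F)$ as an invariant submanifold of a Euclidean representation. Extend our map to the space of all linear maps by Tietze's theorem, and average it over $\U(F)$. Composing with the nearest point projection gives an equivariant map into $\Sub_{j^3}(F)$, defined on a neighborhood of $\Theta_j^0(F,\C)$. By compactness, this neighborhood contains $\Theta_j^\delta(F,\C)$ for small $\delta>0$. (If $\Theta_j^0(F,\C)$ is empty, so is $\Theta_j^\delta(F,\C)$ for small $\delta$.)
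\end{proof}

\section{The construction}\label{S_Ctn}

We first describe one step of the direct system.

\begin{ctn}\label{Ctn_Step}
Let $Y\subset X$ be connected finite complexes, let $x_*\in Y$, and let $F$ be a vector bundle of rank $r$ over $X$. Let $x_1,\ldots,x_n\in X$, and set $x_{n+i}=x_i$ for $1\leq i\leq n$. Let $d\in\Z_{>0}$, let $M>2^dn$ be a power of $2$, and let $N\in\Z_{>0}\cup\{\infty\}$. We define the following objects.
\begin{enumerate}
\item Set $T=M+n$, $I_1=\{1,\ldots,n\}$, and $I_2=\{n+1,\ldots,2n\}$. For $k=1,2$, set $J_k=\{1,\ldots,T\}\setminus I_k$. The sets $J_1$ and $J_2$ have $M$ elements each, they intersect, and they cover $\{1,\ldots,T\}$.

\item Let $\Pi\subset\operatorname O(T)$ be the group of diagonal sign matrices. Let $P_k$ be generated by a permutation which is an $M$-cycle on $J_k$ and fixes $I_k$ pointwise. Set $\pi_k=\Pi\rtimes P_k\subset\operatorname O(T)$. This is a $2$-group, and it acts irreducibly on $\C^{J_k}$.

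\item Let $W$ be the Stiefel manifold of orthonormal $T$-frames in $\mathbb R^{T+N}$. It is connected, $\operatorname O(T)$ acts freely on it, and it is contractible if $N=\infty$. Let $Y'$ be the double mapping cylinder
\[
Y'=(Y\times W/\pi_1)\cup([0,1]\times W/\Pi)\cup(Y\times W/\pi_2),
\]
in which both attaching maps are $[w]\mapsto(x_*,[w])$. Fix $b\in W/\pi_1$. Let $X'$ be the union of $Y'$ and $X\times\{b\}$ along $Y\times\{b\}$.

\item Define $p\colon X'\to X$ to be the first coordinate on $Y\times W/\pi_k$ and on $X\times\{b\}$, and to be $x_*$ on the cylinder.

\item Choose paths $\gamma_1,\ldots,\gamma_T\colon[0,1]\to X$ as follows. For $a\in I_1$, $\gamma_a=x_a$ on $[0,\frac12]$ and $\gamma_a(1)=x_*$. For $a\in I_2$, $\gamma_a(0)=x_*$ and $\gamma_a=x_a$ on $[\frac12,1]$. The other paths are constant at $x_*$.

\item Let $(e_a)$ be the standard basis of $\C^T$. Consider the $\pi_k$-equivariant vector bundle over $X$, and the $\Pi$-equivariant vector bundle over $[0,1]$, with fibers
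\begin{equation}\label{Eq_Fibers}
\bigl(F(x)\otimes\C^{J_k}\bigr)\oplus\bigoplus_{a\in I_k}F(x_a)\otimes\C e_a
\qquad\mbox{and}\qquad
\bigoplus_{a=1}^TF(\gamma_a(t))\otimes\C e_a.
\end{equation}
The groups act trivially on the bases. Take products with $W$ and divide by the groups. The resulting bundles agree at the ends of the cylinder, so they define a vector bundle $F'$ of rank $rT$ over $X'$.

\item Define a unital homomorphism $\varphi\colon\Gamma(X,\End(F))\to\Gamma(X',\End(F'))$ by letting a section act on each summand in \eqref{Eq_Fibers} through its value at the indicated point.
\end{enumerate}
\end{ctn}

For every $x'\in X'$, the representation $\ev_{x'}\circ\varphi$ is a sum of $T$ point evaluations. These include the evaluations at $x_1,\ldots,x_n$, and at least $T-2n$ of them are at $p(x')$.

\begin{lem}\label{L_Rigid}
Take $N=\infty$ in Construction~\ref{Ctn_Step}. Suppose that $\Pair(F)$ has no $2$-adic section over $Y$. Then neither $\Pair(F')$ nor $\Sub_d(F')$ has a $2$-adic section over $Y'$.
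\end{lem}

\begin{proof}
Suppose that one of them does. Apply the corresponding construction, $\Pair$ or $\Sub_d$, to the equivariant vector bundles in \eqref{Eq_Fibers}. Call the resulting bundles $\cK_1,\cK_2\to Y$ and $\cK_0\to[0,1]$. Lemma~\ref{L_Sections}(2) gives $2$-adic sections $s_k$ of $\cK_k^{\pi_k}$ and $s_0$ of $\cK_0^\Pi$.

Let $\mathcal C$ be the path component of $\cK_0^\Pi$ determined by $s_0$. By the compatibility in Lemma~\ref{L_Sections}(2), $\mathcal C$ contains the component of the $\pi_k$-fixed set determined by $s_k(x_*)$, for $k=1,2$. In particular, $\mathcal C$ contains a $\pi_1$-fixed point and a $\pi_2$-fixed point.

A point of $\mathcal C$ gives a $\Pi$-invariant subalgebra $S\subset\End(\bigoplus_aF_a)$ with $\dim(S)>1$. Here $F_1,\ldots,F_T$ are the summands in \eqref{Eq_Fibers}, and in the case of $\Pair$ we let $S$ be the image under the first coordinate projection. We claim that:
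\begin{enumerate}
\item $S$ is block diagonal, that is, $S\subset\bigoplus_a\End(F_a)$.
\item For every $a$, the restriction map $S\to\End(F_a)$ is injective.
\end{enumerate}

In the case of $\Pair$, a group which fixes a point acts trivially on $S$, because the second coordinate projection is injective. This gives (1).

We prove (1) for $\Sub_d$. Let $\chi_a$ be the $a$-th coordinate character of $\Pi$. Then $\Pi$ acts on the $(a,a')$ block through $\chi_a\chi_{a'}$. Join distinct $a$ and $a'$ by an edge if $\chi_a\chi_{a'}$ occurs in $S$. This graph has at most $d$ edges and is constant on $\mathcal C$. So it is invariant under both $P_1$ and $P_2$. If it has an edge, then an endpoint lies in some $J_k$. Every element of $J_k$ is then an endpoint, and there are at least $M/2>d$ edges. Hence the graph has no edges, which is (1).

To prove (2), write $a\sim a'$ if the restriction maps to $F_a$ and $F_{a'}$ have the same kernel in $S$. In a continuous family of homomorphisms on finite-dimensional C*-algebras, the dimension of the kernel is locally constant. Applying this to $F_a$, $F_{a'}$, and $F_a\oplus F_{a'}$, we see that $\sim$ is constant on $\mathcal C$. So it is invariant under $P_1$ and $P_2$. It suffices to show that there is only one class, since the kernels have zero intersection.

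In the case of $\Pair$, the group $\pi_k$ acts trivially on $S$ at a $\pi_k$-fixed point. So each $J_k$ lies in one class, and there is only one class. In the case of $\Sub_d$, there are at most $2^d$ classes, because $S$ has at most $2^d$ ideals. They all have the same size, because $P_1$ and $P_2$ generate a transitive group. This size is at least $T/2^d>n$. So the class of $1\in I_1$ meets $J_1$. Since $P_1$ fixes $1$, this class contains $J_1$, and it therefore has more than $T/2$ elements. So there is only one class, and the claim follows.

Conditions (1) and (2) define an open and closed subbundle of $\cK_1^{\pi_1}$. Since $Y$ is connected, the claim shows that $s_1$ is a $2$-adic section of this subbundle. Fix $a\in J_1$ and an identification $F(x_1)\cong\C^r$. Over $y\in Y$ we have $F_a=F(y)$ and $F_1=F(x_1)$. Sending $S$ to its image in $\End(F_a)\oplus\End(F_1)$ is therefore a map from our subbundle to $\Pair(F)|_Y$. The image of $s_1$ is a $2$-adic section of $\Pair(F)$ over $Y$, which is a contradiction.
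\end{proof}

A \emph{hair} of dimension $m$ is a cube $[0,1]^m$ together with an arc, one end of which is joined to a vertex of the cube. We attach a hair to a space by the other end of the arc.

\begin{ctn}\label{Ctn_Main}
We inductively define connected finite complexes $Y_j\subset X_j$ with fixed metrics, vector bundles $F_j$ over $X_j$, and surjections $p_j\colon X_j\to X_{j-1}$ with $p_j(Y_j)=Y_{j-1}$. We also define unital homomorphisms $\varphi_j\colon A_{j-1}\to A_j$, where $A_j=\Gamma(X_j,\End(F_j))$, and numbers $\delta_j,\beta_j>0$ for $j\geq1$. Let $X_0=Y_0$ be a point and let $F_0=\C$. At stage $j\geq1$ we proceed as follows.
\begin{enumerate}
\item Choose $x_*\in Y_{j-1}$. Choose $x_1,\ldots,x_n\in X_{j-1}$ whose images are $1/j$-dense in $X_i$ for every $i<j$. Set $d=j^3$.

\item Choose a power of two $M>2^dn$ so large that $\ep_j=2n/(M+n)$ satisfies $\ep_j\leq2^{-j}$ and $\ep_j\leq2^{-j}\beta_i^2$ for $1\leq i<j$.

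\item Apply Construction~\ref{Ctn_Step} to $Y_{j-1}\subset X_{j-1}$ and $F_{j-1}$, with a finite $N$ to be specified below. Set $Y_j=Y'$ and $B_j=W/\pi_1$. Let $V_j$ be the vector bundle $W\times_{\pi_1}\C^{J_1}$ over $B_j$.

\item Obtain $X_j$ by attaching finitely many hairs to $X'$. They are attached at points of $Y_j$ whose images are $1/j$-dense in $Y_i$ for every $i\leq j$. We number the hairs of all stages consecutively, and give the $l$-th hair dimension $(l+1)^2$. Pull back $p$, $F'$, and $\varphi$ along the map $X_j\to X'$ which collapses the new hairs. This defines $p_j$, $F_j$, and $\varphi_j$.

\item Choose $\delta_j$ by Lemma~\ref{L_Delta}, applied to $j$ and a fiber of $F_j$. Set $\beta_j=\delta_j/(10j)$.
\end{enumerate}
For $1\leq i\leq j$, set
\[
Y_{i,j}=Y_i\times B_{i+1}\times\cdots\times B_j\subset Y_j
\qquad\mbox{and}\qquad
V_{i,j}=V_{i+1}\otimes\cdots\otimes V_j,
\]
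with $V_{j,j}=\C$. We pull bundles back along coordinate projections without changing notation. We require:
\begin{itemize}
\item[$(\mathrm A_j)$] $\Pair(F_j)$ and $\Sub_{j^3}(F_j)$ have no $2$-adic sections over $Y_j$.
\item[$(\mathrm B_{i,j})$] $\Theta_i^{\delta_i}(F_i,V_{i,j})$ has no $2$-adic section over $Y_{i,j}$.
\end{itemize}
If $N$ were $\infty$ in (3), then $(\mathrm A_j)$ would follow from $(\mathrm A_{j-1})$ by Lemma~\ref{L_Rigid}. (For $j=1$, use $\Pair(\C)=\varnothing$.) For $i<j$, condition $(\mathrm B_{i,j})$ would follow from $(\mathrm B_{i,j-1})$ by Lemma~\ref{L_Sections}(2) and \eqref{Eq_Fix}. By Lemma~\ref{L_Sections}(1), these finitely many conditions all hold for some finite $N$, and we use this $N$ in (3). The remaining condition $(\mathrm B_{j,j})$ follows from $(\mathrm A_j)$ and the choice of $\delta_j$.

Finally, set $A=\varinjlim A_j$, $X=\varprojlim X_j$, and $Y=\varprojlim Y_j\subset X$. Set $\eta_j=\sum_{i>j}\ep_i$. By (2),
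\begin{equation}\label{Eq_Eta}
2\eta_j\leq\beta_j^2\qquad\mbox{for } j\geq1.
\end{equation}
\end{ctn}

The maps $\varphi_j$ are injective, and we regard each $A_j$ as a subalgebra of $A$. For $x\in X$, we write $x(j)$ for its coordinate in $X_j$. The \emph{local dimension} $\dim_x(X)$ is the least covering dimension of a compact neighborhood of $x$.

\begin{lem}\label{L_Basic}
Assume the notation and choices in Construction~\ref{Ctn_Main}.
\begin{enumerate}
\item $A$ is an infinite-dimensional simple separable unital AH algebra.
\item For $x\in X$, the limit $\tau_x=\lim_j\tr\circ\ev_{x(j)}$ exists and satisfies $\tau_x\geq(1-\eta_j)\tr\circ\ev_{x(j)}$ on $A_j$. The map $\mu\mapsto\int\tau_x\,d\mu(x)$ is an affine homeomorphism from the probability measures on $X$ onto $\T(A)$.
\item Let $C_l\subset X$ be the cube of the $l$-th hair. The local dimension of $X$ is $(l+1)^2$ on $C_l$, is $\infty$ on $Y$, and is $1$ elsewhere. For every $y\in Y$ there is a sequence of cubes $C_l$, with $l\to\infty$, which converges to $\{y\}$ in the Hausdorff metric.
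\end{enumerate}
\end{lem}

\begin{proof}
Let $a\in A_i$ be nonzero. For large $j$, it is nonzero at the image of one of the points $x_1,\ldots,x_n$ chosen at stage $j$. Its image in $A_{j-1}$ is then nonzero at that point, so its image in $A_j$ vanishes nowhere and is full. Thus $A$ is simple. The rest of (1) is clear.

For (2), we have $\tr\circ\ev_{x(j)}\geq(1-\ep_j)\tr\circ\ev_{x(j-1)}$ on $A_{j-1}$. Since $\sum_j\ep_j<\infty$, this gives the limit and the inequality. Set $\widehat a(x)=\tau_x(a)$. For $a\in A_j$ we get
\[
|\widehat a(x)-\tr(a(x(j)))|\leq2\eta_j\|a\|.
\]
So $\widehat a$ is continuous. Taking $a$ in the center of $A_j$, with $j$ large, shows that these functions are dense in $C(X)$. Every tracial state on $A_j$ is an average of the traces $\tr\circ\ev_x$. Hence $|\tau(a)|\leq\|\widehat a\|+2\eta_j\|a\|$ for $\tau\in\T(A)$ and $a\in A_j$. Letting $j\to\infty$ gives $|\tau(a)|\leq\|\widehat a\|$. So $\tau$ is represented by a unique probability measure on $X$.

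For (3), a hair with its attaching point removed is open at the stage where it is added, and it is not changed at later stages. So $X\setminus Y$ is the disjoint union of these open sets. A hair added at stage $j$ maps to a single point of $X_{j-1}$. The density condition in Construction~\ref{Ctn_Main}(4) therefore gives cubes converging to any given $y\in Y$. The values of the local dimension follow.
\end{proof}

\section{Expectations of finite index and traces}\label{S_Traces}

For $x\in X$ and $a\in A$, set $\|a\|_{2,x}=\tau_x(a^*a)^{1/2}$. The purpose of this section is to prove the following proposition.

\begin{prp}\label{P_Fiberwise}
Let $A$ be as in Construction~\ref{Ctn_Main}. Let $E\colon A\to B$ be a conditional expectation with a quasi-basis $(u_i)_{i=1}^q$. Then $\|E(a)\|_{2,y}\leq q^{1/2}\|a\|_{2,y}$ for all $y\in Y$ and all $a\in A$.
\end{prp}

The proof takes place in the uniform tracial completion $\cM$ of $A$. This is the C*-algebra of bounded sequences in $A$ which are Cauchy for $\sup_x\|\cdot\|_{2,x}$, modulo null sequences. Every trace on $A$ extends to $\cM$ by continuity, and the traces $\tau_x$ form a faithful family. The GNS representation $\rho_x$ of $\tau_x$ extends to $\cM$, and $\cR_x=\rho_x(A)''=\rho_x(\cM)''$ is a finite factor. By Lemma~\ref{L_Basic}(2) and \cite[Theorem 3]{Oz}, $C(X)$ embeds in the center of $\cM$, with
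\[
\tau_x(fa)=f(x)\tau_x(a)\qquad\mbox{for $f\in C(X)$ and $a\in\cM$}.
\]

By Lemma~\ref{L_Index}(2), $E$ is bounded for the uniform $2$-norm. So it extends to a conditional expectation from $\cM$ onto a subalgebra $\cN$. The quasi-basis identity and Lemma~\ref{L_Index} remain valid for the extension. Note that $E$ maps $C(X)$ into the center $Z(\cN)$. For $x\in X$, define a probability measure $\nu_x$ on $X$ by
\[
\nu_x(f)=\tau_x(E(f)).
\]
It depends continuously on $x$.

\begin{lem}\label{L_Atoms}
Let $\lambda$ be as in Lemma~\ref{L_Index}. If $x'\in\supp(\nu_x)$, then $\nu_x(\{x'\})\geq\lambda/(q+1)$.
\end{lem}

\begin{proof}
Set $\cN_x=\rho_x(\cN)''$. Let $z$ be a nonzero central projection of $\cN_x$, and set $k=\lfloor1/\tau_x(z)\rfloor$. Since $\cR_x$ is a finite factor, it contains partial isometries $v_1,\ldots,v_k$ with initial projection $z$ and orthogonal ranges. So the right $\cN_xz$-module $L^2(\cR_x)z$ contains $k$ orthogonal copies of $L^2(\cN_xz)$. This module is generated by the $q$ vectors $\rho_x(u_i)z$. Since $\cN_xz$ is finite, we get $k\leq q$, and so $\tau_x(z)>1/(q+1)$. It follows that $\tau_x|_{Z(\cN)}$ is a finite convex combination of characters, each with weight greater than $1/(q+1)$.

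It now suffices to show that, for a character $\chi$ of $Z(\cN)$, the measure $\chi\circ E$ on $X$ has mass at least $\lambda$ at every point $x'$ of its support. Let $f\in C(X)_+$ be equal to $1$ near $x'$. Choose $g\in C(X)_+$ with $fg=g$ and $\chi(E(g))>0$. Since $g$ is central, $gE(f)\geq\lambda gf=\lambda g$. Applying $\chi\circ E$ gives $\chi(E(g))\chi(E(f))\geq\lambda\chi(E(g))$. So $\chi(E(f))\geq\lambda$, as desired.
\end{proof}

\begin{lem}\label{L_Dirac}
We have $\supp(\nu_y)=\{y\}$ for all $y\in Y$.
\end{lem}

\begin{proof}
Set $\Lambda=\{(x,x')\colon x'\in\supp(\nu_x)\}$. By Lemma~\ref{L_Atoms} and continuity of $x\mapsto\nu_x$, the set $\Lambda$ is closed. Also, there is $k$ such that each $\supp(\nu_x)$ has at most $k$ points.

We claim that $\Lambda$ is symmetric. Let $f,g\in C(X)_+$. Then $gE(f)=0$ if and only if $\Lambda$ does not meet $\{g>0\}\times\{f>0\}$. In that case, applying $E$ gives $E(g)E(f)=0$. The positive elements $f$, $E(f)$, and $E(g)$ commute, so
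\[
0\leq\lambda fE(g)\leq E(f)E(g)=0.
\]
Thus $\Lambda$ does not meet $\{f>0\}\times\{g>0\}$. Since $\Lambda$ is closed, the claim follows.

Let $(x,x')\in\Lambda$, and let $L$ be a compact neighborhood of $x$. Set $\Lambda_L=\Lambda\cap(L\times X)$, and let $L'$ be its image under the second projection. By symmetry, $\nu_{x'}$ gives positive mass to the interior of $L$. By continuity, so does $\nu_{x''}$ for all $x''$ near $x'$. So $L'$ is a neighborhood of $x'$. Both projections from $\Lambda_L$ are at most $k$-to-one. The Hurewicz theorems on maps which raise or lower dimension \cite[1.12.2 and 1.12.4]{En} give
\[
\dim(L')\leq\dim(\Lambda_L)+k-1\leq\dim(L)+k-1.
\]
Therefore $\dim_{x'}(X)\leq\dim_x(X)+k-1$, and the same holds with $x$ and $x'$ exchanged.

By Lemma~\ref{L_Basic}(3), for all sufficiently large $l$ we get $\supp(\nu_x)\subset C_l$ whenever $x\in C_l$. Now take cubes converging to $\{y\}$, and use continuity of $x\mapsto\nu_x$.
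\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_Fiberwise}]
Let $y\in Y$. For $f\in C(X)_+$ we have
\[
\tau_y^E(f)=\sum_i\tau_y(E(u_i^*u_if))\leq\sum_i\|u_i\|^2\,\nu_y(f).
\]
By Lemma~\ref{L_Dirac}, the measure representing the trace $\tau_y^E$ is supported at $y$. So $\tau_y^E=c\tau_y$ for some $c\leq q$. Therefore
\[
\|E(a)\|_{2,y}^2\leq\tau_y(E(a^*a))\leq\tau_y^E(a^*a)\leq q\|a\|_{2,y}^2.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{S_Proof}

\begin{proof}[Proof of Theorem~\ref{T_Main}]
Let $A$ be as in Construction~\ref{Ctn_Main}. Suppose that $E\colon A\to B$ is a conditional expectation onto a proper subalgebra, with a quasi-basis $(u_i)_{i=1}^q$. Let $\lambda$ be as in Lemma~\ref{L_Index}. We will produce a section which contradicts $(\mathrm B_{j,m})$ for some $j\leq m$.

Choose a contraction $a\in\bigcup_iA_i$ with $E(a)\neq a$. Since $A$ is simple and $X$ is compact, there is $\gamma>0$ such that $\|E(a)-a\|_{2,x}\geq\gamma$ for all $x\in X$. Fix $j\geq\max(q,\,1/\lambda,\,2/\gamma)$ with $a\in A_j$, and write $\beta=\beta_j$.

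Realize $F_j$ as the range of a projection $P\in M_k(C(X_j))$. For $y\in Y_j$ and $t\in\End(F_j(y))=P(y)M_kP(y)$, define
\[
\sigma_y(t)=P\bigl[t+\tr(t)(1-P(y))\bigr]P\in A_j.
\]
Then $\sigma_y$ is unital and completely positive, $\sigma_y(t)(y)=t$, and $\sigma_y(t)$ is jointly continuous in $y$ and $t$. In particular, $\{E(\sigma_y(t))\colon y\in Y_j,\ \|t\|\leq1\}$ is compact.

There are $m\geq j$ and a unital completely positive map $\Psi\colon A\to A_m$ which is within $\beta$ of the identity on this compact set. Indeed, $A$ is nuclear, and a unital completely positive map from a matrix algebra to $A$ can be approximated by one with values in some $A_m$.

Let $x\in Y_{j,m}$, with first coordinate $y\in Y_j$. By \eqref{Eq_Fibers}, $F_m(x)$ has the direct summand $F_j(y)\otimes V_{j,m}(x)$, which varies continuously with $x$. Let $\kappa_x$ be evaluation at $x$ followed by compression to this summand. It is a unital completely positive map on $A_m$, and $\kappa_x(b)=b(y)\otimes1$ for $b\in A_j$. Define
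\[
\theta_x=\kappa_x\circ\Psi\circ E\circ\sigma_y\colon\End(F_j(y))\to\End\bigl(F_j(y)\otimes V_{j,m}(x)\bigr).
\]
These maps are unital and completely positive, and they depend continuously on $x$. It remains to show that each $\theta_x$ satisfies the three conditions of Definition~\ref{D_Theta} with $\delta=\delta_j$.

Fix $x$, and choose $\widehat x\in Y$ with $\widehat x(m)=x$. We first claim that
\begin{equation}\label{Eq_Norms}
\bigl|\,\|\kappa_x(b)\|_2-\|b\|_{2,\widehat x}\bigr|\leq\beta\|b\|\qquad\mbox{for all } b\in A_m.
\end{equation}
By Lemma~\ref{L_Basic}(2), the numbers $\|b\|_{2,\widehat x}^2$ and $\|b(x)\|_2^2$ differ by at most $\eta_m\|b\|^2$. The complement of our summand has normalized trace at most $\eta_j-\eta_m$. So $\|b(x)\|_2^2$ and $\|\kappa_x(b)\|_2^2$ differ by at most $2(\eta_j-\eta_m)\|b\|^2$. The claim now follows from \eqref{Eq_Eta}.

For a contraction $t\in\End(F_j(y))$, set $b_t=\sigma_y(t)$ and $c_t=\Psi(E(b_t))$. These are contractions in $A_m$, and
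\begin{equation}\label{Eq_bc}
\kappa_x(b_t)=t\otimes1,\qquad\kappa_x(c_t)=\theta_x(t),\qquad\|c_t-E(b_t)\|\leq\beta.
\end{equation}

We prove condition (1). If $0\leq t\leq1$, then Lemma~\ref{L_Index}(1) gives
\[
c_t\geq E(b_t)-\beta1\geq j^{-1}b_t-\beta1.
\]
Now apply $\kappa_x$, and note that $\beta\leq\delta_j$.

We prove condition (2). Let $s$ and $t$ be contractions. We use \eqref{Eq_Norms}, \eqref{Eq_bc}, and $E\circ E=E$ at the first step, Proposition~\ref{P_Fiberwise} at the second step, and \eqref{Eq_Norms} and \eqref{Eq_bc} again at the third step:
\begin{align*}
\|\theta_x(s)-\theta_x(t)\|_2
&\leq\|E(b_s-E(b_t))\|_{2,\widehat x}+4\beta\\
&\leq j\|b_s-E(b_t)\|_{2,\widehat x}+4\beta\\
&\leq j\|s\otimes1-\theta_x(t)\|_2+(3j+4)\beta.
\end{align*}
Since $(3j+4)\beta\leq\delta_j$, this is condition (2).

We prove condition (3). Take $t=a(y)$. Then $\kappa_x(a-b_t)=0$, so $\|a-b_t\|_{2,\widehat x}\leq2\beta$ by \eqref{Eq_Norms}. We use \eqref{Eq_Norms} and \eqref{Eq_bc} at the first step, Proposition~\ref{P_Fiberwise} at the second step, and $\delta_j\leq1/j\leq\gamma/2$ at the last step:
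\begin{align*}
\|\theta_x(t)-t\otimes1\|_2
&\geq\|E(b_t)-b_t\|_{2,\widehat x}-3\beta\\
&\geq\|E(a)-a\|_{2,\widehat x}-(2j+5)\beta
\geq\gamma-\delta_j\geq1/j.
\end{align*}

Thus $x\mapsto\theta_x$ is a section of $\Theta_j^{\delta_j}(F_j,V_{j,m})$ over $Y_{j,m}$. This contradicts $(\mathrm B_{j,m})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C_Main}]
If a finite group acts on $A$, then Lemma~\ref{L_Fixed} and Theorem~\ref{T_Main} show that the fixed point algebra is $A$. So $\Aut(A)$ is torsion free. A nontrivial action of a compact Lie group gives a faithful action of a nontrivial compact Lie group, and such a group has torsion. This proves (1).

For (2), let $H\subset G$ be a proper subgroup of finite index. The canonical expectation from $C^*_{\mathrm r}(G,D,\alpha)$ onto the proper subalgebra $C^*_{\mathrm r}(H,D,\alpha|_H)$ has a quasi-basis, given by the unitaries of a set of left coset representatives.

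For (3), the gauge action would be a nontrivial action of the circle.

For (4), a nontrivial projection $e$ would give the automorphism $\Ad(1-2e)$, which has order two because $A$ is simple. If $A$ were $\cZ$-stable, then the flip on $\cZ\otimes\cZ$ would give an automorphism of order two. Finally, if $\rc(A)=0$, then $A$ has strict comparison. It is then $\cZ$-stable by the Toms--Winter theorem \cite[Theorem A]{EH}.
\end{proof}

\section{Open problems}\label{S_Open}

The dimensions in Construction~\ref{Ctn_Main} come from a compactness argument. So our method gives no upper bound for the radius of comparison or the stable rank of $A$.

\begin{qst}
Let $D$ be an infinite-dimensional simple separable unital nuclear C*-algebra which has finite radius of comparison, or which has stable rank one. Must $D$ carry a nontrivial action of a finite group?
\end{qst}

Theorem~\ref{T_Main} concerns $A$ itself and not its Morita equivalence class. For example, $M_2(A)$ has inner automorphisms of order two.

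\begin{qst}
Is there an infinite-dimensional simple separable unital nuclear C*-algebra $D$ such that $\operatorname{Out}(M_n(D))$ is torsion free for every $n$?
\end{qst}

Our proof also says nothing about torsion free compact groups.

\begin{qst}
Can the group of $p$-adic integers act nontrivially on the algebra of Theorem~\ref{T_Main}?
\end{qst}

\end{document}
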